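\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}\newcommand{\A}{\mathbb A}\newcommand{\TT}{\mathbb T}
\newcommand{\VV}{\mathbb V}\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}\newcommand{\cX}{\mathcal X_{(\emptyset,0)}}
\newcommand{\fp}{\mathfrak p}\newcommand{\fL}{\mathfrak L}\newcommand{\fX}{\mathfrak X}
\newcommand{\fa}{\mathfrak a}\newcommand{\sV}{\mathsf V}\newcommand{\sW}{\mathsf W}
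\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\ur}{\mathrm{ur}}
\newcommand{\Fr}{\mathrm{Fr}}\newcommand{\Sel}{\mathrm{Sel}}\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Char}{char}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[The BDP main conjecture in any even weight and slope]{The BDP Iwasawa main conjecture for modular forms of any even weight and any slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a newform of even weight on $\Gamma_0(N)$, let $p\ge5$ be a prime not dividing $N$, and let $K$ be an imaginary quadratic field in which the primes dividing $Np$ split. Assuming that the $p$-adic Galois image of $f$ contains $\SL_2(\Z_p)$, we prove the Iwasawa main conjecture for the Bertolini--Darmon--Prasanna $p$-adic $L$-function. Both inclusions are obtained integrally, with no condition on the weight, the slope or the ramification of $f$.
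\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background and main results}
Fix a prime $p\ge5$ and an identification $\C=\C_p$. Let $f=\sum a_nq^n$ be a newform of weight $2r\ge2$ on $\Gamma_0(N)$, where $p\nmid N$, and let $K\subset\C$ be an imaginary quadratic field of discriminant $d_K$. Let $\cO$ be the ring of integers of a finite extension of $\Q_p$ containing the $a_n$, with uniformizer $\varpi$ and residue field $\F$. Let $V$ be the self-dual Tate twist of the Galois representation of $f$, and let $T\subset V$ be a stable $\cO$-lattice. We use two hypotheses.
\begin{itemize}
\item[(Heeg)] Every prime dividing $Np$ splits in $K$.
\item[(Im)] In some basis of $T$, the image of $G_\Q$ contains $\SL_2(\Z_p)$.
\end{itemize}

Write $p=\fp\bar\fp$, with $\fp$ induced by $K\subset\C_p$. Let $\Gamma$ be the Galois group of the anticyclotomic $\Z_p$-extension $K_\infty/K$. Put $\Lambda=\cO[[\Gamma]]=\cO[[X]]$, where $1+X$ generates $\Gamma$, and $\Lambda^\ur=\hat\cO^\ur[[\Gamma]]$. Let $\fL(f/K)\in\Lambda^\ur$ be the $p$-adic $L$-function of Bertolini--Darmon--Prasanna and Brako\v cevi\'c \cite{BDP,Br}. Let $\cX(f)$ be the dual of the Selmer group over $K_\infty$ that is relaxed at $\fp$ and strict at $\bar\fp$. The main conjecture (see the introduction of \cite{Hs}) asserts that $\fL(f/K)^2$ is a characteristic power series of $\cX(f)$. Kobayashi--Ota and Lei--Zhao obtained one inclusion.

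\begin{theorem}[{\cite[Theorem 1.5]{KO}, \cite[Theorems A and B]{LZ}}]\label{thm:old}
Assume \emph{(Heeg)}, that $N>3$, that $p\nmid h_K\varphi(N)$, and that $d_K<-4$ is odd or divisible by $8$. Assume that the image of Deligne's representation contains every element of $\GL_2(\Z_p)$ with determinant in $(\Z_p^\times)^{2r-1}$. Then $\cX(f)$ is torsion and
\[\fL(f/K)^2\in\Char_\Lambda(\cX(f))\Lambda^\ur[1/p].\]
If $r=1$ and $\ord_p(a_p)\ge\frac1{p+1}$, or if $f$ is congruent to such a form, then $p$ need not be inverted.
\end{theorem}

We prove the whole conjecture, under weaker hypotheses.

\begin{lthm}\label{thmA}
Assume \emph{(Heeg)} and \emph{(Im)}. Then $\cX(f)$ is a torsion $\Lambda$-module and
\[\Char_\Lambda(\cX(f))\,\Lambda^\ur=\fL(f/K)^2\,\Lambda^\ur .\]
In particular, $\cX(f)$ is finitely generated over $\cO$.
\end{lthm}

The last assertion follows from the equality, because $\mu(\fL(f/K))=0$ by \cite[Theorem B]{Hs}. For a form without complex multiplication, (Im) holds for almost all $p$ by work of Momose and Ribet \cite{Ri}. We therefore obtain:

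\begin{lthm}
Let $f$ be a non-CM newform on $\Gamma_0(N)$, and suppose that the primes dividing $N$ split in $K$. Then the main conjecture holds for $f$ at all but finitely many of the primes that split in $K$.
\end{lthm}

The equality was known, under various hypotheses, for ordinary elliptic curves \cite{BCK,BCS}, for supersingular elliptic curves \cite{CW}, and for ordinary forms of higher weight \cite{LPV}. The lower bounds on Selmer groups in these works come from Eisenstein congruences. At non-ordinary primes the basic result of this kind is \cite{CLW1}. It has led to cases of Kato's main conjecture under hypotheses on the level and the weight \cite{CLW2}, or on the residual ramification \cite{FW}. Our proof uses none of these results, nor Theorem~\ref{thm:old}. We do not treat $p\le3$, primes dividing $N$, or small Galois images.

\subsection{Strategy of proof}
We bound the Selmer group from below using congruences for theta lifts from a definite $\mathrm U(2)$ to a definite $\mathrm U(2j+2)$, over an auxiliary real quadratic field. The norm of such a lift is an $L$-value at distance $j$ from the centre. We take $j$ large as an integer, which makes it possible to prove that the lift does not vanish. We also take $j$ small $p$-adically, which brings the $L$-value back to the centre. The steps are as follows.
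\begin{itemize}
\item In \S\ref{sec:theta} we interpolate the lifts over $\Lambda$ and prove the non-vanishing. The facts about theta functions that this requires are proved in Appendix~\ref{app}.
\item In \S\ref{sec:eta} we place the congruence ideal of this family between the $p$-adic $L$-function and the characteristic ideal. This gives a lower bound for $f$ together with a quadratic twist, and for their twists by tame ring class characters.
\item In \S\ref{sec:proof} we choose the tame characters so that the algebraic side vanishes to the least order that the analytic side allows. This forces equality, including for the power of $p$.
\end{itemize}

Several ideas are borrowed. Lee \cite{Lee} constructed primitive Hida families of theta lifts from $\mathrm U(1)$ to a definite $\mathrm U(2)$, and Liu \cite{Liu} studied test vectors at $p$ for lifts of Hida families. Lifts from a definite $\mathrm U(2)$ to $\mathrm U(3,1)$ are used to bound Selmer groups of elliptic curves in \cite{OA}. Base change to a real quadratic field is used in \cite{BCS}. The construction of Selmer classes is that of Wiles \cite{Wi}, in the language of \cite{BC}. The argument of \S\ref{sec:proof} is modelled on Kurihara's \cite{Ku}, with the Chebotarev argument of Kolyvagin and Mazur--Rubin \cite{MR}.

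\section{Selmer groups and $p$-adic $L$-functions}\label{sec:sel}
From now on (Heeg) and (Im) are assumed. We enlarge $\cO$ whenever convenient. Since $\SL_2(\Z_p)$ is perfect, it lies in the image of $G_L$ for every solvable extension $L/\Q$.

The cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$, and $\Fr_w$ is a geometric Frobenius. We write $V\chi=V|_{G_K}\otimes\chi$, so that $L(V\chi,s)$ has centre $s=0$ for anticyclotomic $\chi$. For such $\chi$ we have $L(V\chi,s)=L(V\chi^{-1},s)$. Let $\fX_\kappa$ be the set of characters of $\Gamma$ of Hodge--Tate weight $\kappa\in\Z$ at $\fp$. It is a coset of the group of characters of finite order.

\subsection{Selmer complexes}
Let $\Psi:G_K\to\Lambda^\times$ be the tautological character. Then $\cX(f)$ is the Pontryagin dual of the group of classes in $H^1(K,T\Psi\otimes_\Lambda\Lambda^\vee)$ that are locally trivial at every place other than $\fp$.\footnote{Duals carry the untwisted action of $\Lambda$, and $\fL(f/K)$ is normalized to interpolate on $\fX_\kappa$ for $\kappa\ge r$. The other common convention applies $\gamma\mapsto\gamma^{-1}$ to both sides of the conjecture.}

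\begin{lemma}\label{lem:disj}
Let $\chi$ be a character of $\Gamma$, $\psi$ a ring class character of finite order, and $w\mid p$. No power of $\varepsilon$ is a constituent of $V\psi\chi|_{G_{K_w}}$.
\end{lemma}
\begin{proof}
Otherwise $\chi$ is Hodge--Tate at $w$, so $\psi\chi$ is an algebraic Hecke character, pure of weight $0$. But $V$ is crystalline and pure of weight $-1$, while powers of $\varepsilon$ have even weight.
\end{proof}

Let $R$ be a complete noetherian local $\cO$-algebra with finite residue field. Let $\chi:G_K\to R^\times$ be unramified outside $cp$, where $(c,Np)=1$. For a finite set $S\not\ni p$ of primes containing those that divide $Nc$, put
\[C^S(\chi)=\mathrm{Cone}\big(R\Gamma(G_{K,S\cup\{p\}},T\chi)\to R\Gamma(K_{\bar\fp},T\chi)\big)[-1].\]
Let $C_c(\chi)$ be obtained by taking $S=\{\ell\mid Nc\}$ and imposing also, at each $w\mid N$, the local condition $U_w=[T^{I_w}\chi\xrightarrow{\Fr_w-1}T^{I_w}\chi]$. Put $P_w(\chi)=\det(1-\Fr_w\mid(T\chi^{-1})^{I_w})$. If $w$ lies over a split prime $\ell\nmid Ncp$, then
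\begin{equation}\label{eq:euler}
P_w(\chi)=1-\ell^{-r}a_\ell\sigma+\ell^{-1}\sigma^2,\qquad\sigma=\chi(\Fr_w)^{-1}.
\end{equation}

\begin{lemma}\label{lem:cx}
\begin{enumerate}
\item Each of $C^S(\chi)$ and $C_c(\chi)$ is represented by a square matrix in degrees $1,2$. The determinants $\cD^S(\chi)$ and $\cD_c(\chi)$, defined up to $R^\times$, commute with base change.
\item Relaxing the condition at $w\nmid Ncp$ multiplies the determinant by $P_w(\chi)$. For $R=\Lambda$, the same holds at $w\mid N$ after inverting $p$.
\item $\cD_1(\Psi)$ generates $\Char_\Lambda(\cX(f))$, which is read as $0$ if $\cX(f)$ is not torsion.
\end{enumerate}
\end{lemma}
\begin{proof}
The complexes are perfect, commute with base change, and have Euler characteristic $0$. Over the residue field, $H^0$ and $H^3$ vanish by Poitou--Tate duality, since $(T/\varpi)^{G_K}=0$. This proves (1). The cone of $U_w\to R\Gamma(K_w,T\chi)$ is computed by $\Fr_w-1$ on $H^1(I_w,T)\otimes\chi$, which gives (2).

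For (3), the dual of $H^1(C_1(\Psi)\otimes\Lambda^\vee)$ is the cokernel of the transposed matrix. Primes above $Np$ are split, hence finitely decomposed in $K_\infty$. So for $w\mid N$ we have $H^1(U_w\otimes\Lambda^\vee)=0$, and $H^0(U_w\otimes\Lambda^\vee)$ has finite index in $H^0(K_w,T\Psi\otimes\Lambda^\vee)$. Also $H^0(K_{\bar\fp},T\Psi\otimes\Lambda^\vee)$ is finite by Lemma~\ref{lem:disj}. Hence $H^1(C_1(\Psi)\otimes\Lambda^\vee)$ maps onto the Selmer group with finite kernel.
\end{proof}

\subsection{Interpolation}
An \emph{Iwasawa function} is a non-zero multiple of a series in $\cO_{\C_p}[[X]]$ that has a unit coefficient. It has finitely many zeros. Every non-zero element of $\tilde\Lambda=\C_p\otimes_{\hat\cO^\ur}\Lambda^\ur$ is an Iwasawa function.

For functions $a,b$ on $\fX_\kappa$, write $a\approx b$ if $a(\chi)=c_n\zeta_\chi b(\chi)$ for all $\chi$ of sufficiently large conductor $p^n$. Here $c_n\neq0$ depends only on $n$, and $\zeta_\chi$ is a root of unity. A Gauss sum of conductor $p^n$, $n\ge2$, is $p^{n/2}$ times a root of unity. Thus $\approx$ ignores Gauss sums, as well as periods and $\Gamma$-factors. By the next lemma it still determines zeros.

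\begin{lemma}\label{lem:rigid}
A quotient $Q$ of Iwasawa functions with $Q\approx1$ on $\fX_\kappa$ has no zeros or poles.
\end{lemma}
\begin{proof}
Fix $\nu\ne1$ of finite order. If $\chi\in\fX_\kappa$ has large conductor, then $Q(\chi\nu)/Q(\chi)$ is a root of unity. For an integral series $g$ with a unit coefficient, we have $g(\chi\nu)\equiv g(\chi)$ modulo $\nu(X)$, and $|g(\chi)|\to1$ as the conductor grows. So these roots of unity lie in a disc of radius $<1$ about $1$, and are killed by a fixed integer $k$. A bounded series vanishing at almost all points of $\fX_\kappa$ is zero, so $Q(\chi\nu)^k=Q(\chi)^k$ identically. The divisor of $Q$ is thus finite and invariant under every $\nu$. Hence it is zero.
\end{proof}

Let $c$ be a square-free product of split primes not dividing $Np$, and let $K[cp^\infty]$ be the ring class field. We recall the construction of \cite[\S3]{CH}.\footnote{If $N\le2$, view $f$ at an auxiliary level divisible only by split primes.} The series $f^\flat=\sum_{p\nmid n}n^{-r}a_nq^n$ is a $p$-adic modular form of weight zero. Its Serre--Tate expansions at the CM points of conductor $c$ define an $\hat\cO^\ur$-valued measure $\fL_c$ on $\Gal(K[cp^\infty]/K)$. We normalize $\fL_c$ by a unit so that the following holds. Its value at a finite order character $\chi$, of conductor $p^n>1$ at $p$, is $\sum_\sigma\chi(\sigma)f^\flat(x_{cp^n}^\sigma)$ times a local constant at $\fp$. Here $x_{cp^n}$ is the standard Heegner point of conductor $cp^n$. The trace relation for Heegner points then gives, for $\ell=w\bar w$ dividing $c$,
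\begin{equation}\label{eq:norm}
\fL_c\longmapsto E_\ell\,\fL_{c/\ell},\qquad E_\ell=\ell^{1-r}a_\ell-\Fr_w-\Fr_w^{-1}.
\end{equation}
For a ring class character $\psi$ of conductor $c$, define $\fL_\psi\in\Lambda^\ur$ by $\fL_\psi(\chi)=\fL_c(\psi\chi)$. For $\psi=1$ this is $\fL(f/K)$.

\begin{theorem}\label{thm:L}
Let $\psi$ be as above.
\begin{enumerate}
\item \emph{(\cite[Theorems A and B]{Hs}, \cite[Proposition 3.8]{CH})} We have $\varpi\nmid\fL_\psi$, and $\fL_\psi(\chi)^2\approx L(V\psi\chi,0)$ on $\fX_\kappa$ for every $\kappa\ge r$.
\item \emph{(\cite[Theorem 5.1]{Hi})} There is a bounded power series $\mathcal H(\chi,s)$ in $X$ and $(1+p)^s-1$ with the following property. For $j\ge0$ divisible by $p-1$ and $s\in\{0,j\}$,
\[\mathcal H(\chi,s)\approx L(V\psi\chi,s)/\Omega(\chi)\quad\text{on }\fX_{j+r},\]
where $\Omega(\chi)\neq0$ does not depend on $s$.
\end{enumerate}
\end{theorem}

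Part (2) is a weak form of Hida's formula, applied to the measure $\phi\mapsto\sum_{p\nmid n}\phi(n)a_nq^n$ and to the CM Hida family attached to $\psi$. Only the CM family has to be ordinary. Indeed, $L(V\psi\chi,s)$ is the Rankin product of a twist of $f$ by a character of $p$-power conductor with a member of this family of weight $2j+2r+1$. We use Hida's formula at the central and the leftmost critical points, together with the functional equation $L(V\psi\chi,-j)\approx L(V\psi\chi,j)$. The factors that distinguish these two points are $\approx1$, and all other factors are collected in $\Omega(\chi)$.

By (1), $\mathcal H(\cdot,0)\ne0$. Let $\langle\varepsilon\rangle$ be the pro-$p$ part of $\varepsilon$, and put
\[\cL^S(\chi,s)=\fL_\psi(\chi)^2\,\frac{\mathcal H(\chi,s)}{\mathcal H(\chi,0)}\prod_{w\mid S}P_w(\psi\chi\langle\varepsilon\rangle^{-s}),\qquad
\cD^S(\chi,s)=\cD^S(\psi\chi\langle\varepsilon\rangle^{-s}).\]
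For $j$ as in the theorem, we obtain
\begin{equation}\label{eq:interp}
\cL^S(\chi,j)\approx L^S(V\psi\chi,j)\quad\text{on }\fX_{j+r}.
\end{equation}
No factor $P_w$ vanishes identically on $s=0$. For split $w$ this holds because $\Fr_w\neq1$ in $\Gamma$, and for the other $w$ it follows from Deligne's bound.

\section{A family of theta lifts}\label{sec:theta}
Call a real quadratic field $F$ \emph{admissible} for $f$ if $p$ splits in $F$, all primes dividing $d_F$ split in $K$, and one of these primes does not divide $N$. The twist $f'$ of $f$ by $F$ then satisfies (Heeg) and (Im). In this section and the next we fix such an $F$. We also fix a ring class character $\psi$ of $p$-power order, whose conductor $d$ is a square-free product of split primes not dividing $Npd_F$. Put $E=FK$, $F_p=F\otimes\Q_p$ and $\cO_p=\cO_F\otimes\Z_p$, and let $\Nm:F_p\to\Q_p$ be the norm.

\subsection{The groups and the test vectors}
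Let $\sW$ be the totally definite quaternion algebra over $F$ that is split at all finite places. We regard it as a hermitian plane over $E$. Let $j\ge4$ be divisible by $p-1$, and put
\[\sV=\sW^{\oplus(j+1)},\qquad m=2j+2,\qquad G=\mathrm U(\sW),\qquad H=\mathrm U(\sV).\]
Both groups are compact at infinity and quasi-split at all finite places. Base change $f$ to $F$, transfer it to $\sW^\times/F^\times$, and pull it back along $G\to\sW^\times/F^\times$. Let $\pi$ be an irreducible constituent.

Fix a lattice in $\sW$ that is self-dual at $p$. Choose a finite set $S\not\ni p$ of primes, containing those that divide $2Nd\,d_Kd_F$, so large that:
\begin{itemize}
\item outside $S$ the lattice is self-dual, and $\pi$ is spherical for its stabilizer $U_G^S$;
\item $G(\A_f)=G(F)G_SU_G^S$;
\item the induced lattice in $\sW\otimes_E\sW$, viewed as a hermitian space over $K$, has an orthogonal basis over $\cO_K[1/S]$.
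\end{itemize}
This choice does not depend on $j$.

Let $\omega$ be the Weil representation of $G\times H$ with trivial splitting characters \cite{HKS}, which is allowed because both dimensions are even. We use the models of Appendix~\ref{app}. At $p$ and at infinity these are the Schwartz functions and the polynomials on $Y=M_{2\times m}(F_p)$. An element $(g,h)$ acts by $\Phi(y)\mapsto\Phi(g^{-1}yh)$, multiplied by
\begin{equation}\label{eq:action}
|\det g|^{-m/2}|\det h|\ \text{ at }p,\qquad \Nm(\det g)^{-m/2}\Nm(\det h)\ \text{ at infinity}.
\end{equation}
Write $y=(y_1,y_2)$, where $y_1$ is the $2\times2$ block that belongs to the first summand of $\sV$. Let $Y_0$ be the set of integral matrices.

The polynomial $\Nm(y_{11})^{2r-2}$ generates an irreducible representation $\tau\boxtimes\xi$ of $G\times H$. By \eqref{eq:action}, $\tau^\vee=\pi_\infty\otimes\Nm(\det)^{j+r}$. For $\chi\in\fX_{j+r}$, define an automorphic character $\tilde\chi$ of $\mathrm U(1)$ by $\tilde\chi(z/\bar z)=(\psi\chi)^{\pm1}(\Nm_{E/K}z)$. The sign is fixed so that $\pi_\chi=\pi\otimes\tilde\chi\circ\det$ has archimedean component $\tau^\vee$. Put $\nu_\chi=\tilde\chi|_{\cO_p^\times}$ and
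\[\varphi_\chi(y)=\begin{cases}\nu_\chi(\det y_1)&\text{if }y\in Y_0\text{ and }y_1\in\GL_2(\cO_p),\\0&\text{otherwise.}\end{cases}\]
The character $\nu_\chi$ differs from the $p$-adic avatar of $\tilde\chi$ by $\Nm^{\pm(j+r)}$. It is therefore the specialization of a character $\boldsymbol\nu:\cO_p^\times\to\Lambda^\times$. This defines a continuous function $\varphi_\chi$ for every character $\chi$ of $\Gamma$, and it varies $p$-adically continuously with $(\chi,j)$. In the same way, $\tilde\chi(\det g)$ is defined for all $\chi$ when $g\in G_S$.

Outside $S\cup\{p\}$ we use the vectors fixed by the lattices. For $v\mid S$, write the sum of the second and third summands of $\sV_v$ as $X_v\oplus X_v^*$, with both terms totally isotropic. Let $\omega_S^\circ\subset\omega_S$ be the tensor product of the subspaces defined in \S\ref{app:loc}.

Fix a small compact open subgroup $U_G\subset G_S$. Let $\cN\neq0$ be the finite-dimensional space of $\tau$-valued forms on $G$ of weight $\pi_\infty$ and level $U_GU_G^S$ that have the Hecke eigenvalues of $\pi$ outside $S$. For $\phi\in\cN$, $\varphi\in\omega_S$ and $\chi\in\fX_{j+r}$, let $\Theta_\varphi(\phi)_\chi$ be the theta lift of $\phi\cdot\tilde\chi\circ\det$ formed with $\varphi$, $\varphi_\chi$ and $\tau\boxtimes\xi$. It is a $\xi^\vee$-valued form on $H$.

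By Proposition~\ref{prop:meas} (with $S$ enlarged if necessary), its value at $h\in H(\A_f)$ with $h_p=1$ takes a vector $e\in\xi$ to a non-zero constant times
\begin{equation}\label{eq:lift}
\sum_g\tilde\chi(\det g)\int_{Y_0}(\phi(g)\otimes e)\,\varphi_\chi\,d\mu_{(g,h)\varphi}.
\end{equation}
Here $g\in G_S$ runs through representatives of $G(F)\backslash G(\A_f)/U'U_G^S$, for any sufficiently small $U'$, and $\phi(g)\otimes e$ is viewed as a polynomial on $Y$.

\subsection{Ordinary forms}
Fix a neat level $U$ for $H$ away from $p$, hyperspecial outside $S$. Let $I_n\subset\GL_m(\cO_p)$ consist of the matrices $\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ with $A$ of size $2$ and $C\equiv0\bmod p^n$. Let $\Lambda_n$ be the largest quotient of $\Lambda$ in which $\boldsymbol\nu(1+p^n\cO_p)=1$. It is reduced and finite flat over $\cO$, and its points lie in $\fX_{j+r}$.

Choose a lattice $\xi^\vee_\cO$ stable under the group scheme $\GL_m$. The forms with values in $\xi^\vee_\cO\otimes\Lambda_n$, level $UI_n$ and character $\boldsymbol\nu(\det A)$ make up a finite free $\Lambda_n$-module. For $v\mid p$ and $1\le i\le2j$, put $t_{v,i}=\mathrm{diag}(1_{m-i},p^{-1}1_i)$. Let $T_{v,i}$ be $p^{-i}$ times its double coset operator. These operators commute, and they are integral by \eqref{eq:action}. Put $t=\prod_vt_{v,2j}$ and $U_p=\prod_vT_{v,2j}$.

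Let $\cM_n$ be the summand on which $U_p$ is invertible. Over $\Lambda_n$, the operator $U_p$ takes level $I_{n+1}$ to level $I_n$. Hence $\cM_{n+1}\otimes\Lambda_n=\cM_n$, and $\cM=\varprojlim\cM_n$ is finite free over $\Lambda$.

Repeat these constructions with $\omega^\vee$ and the contragredients of all the other data. We obtain $\cN'$, $\Theta'_{\varphi'}$ and $\cM'$, where the level at $p$ is now the transpose $t^nI_nt^{-n}$ of $I_n$. The space $\cN'$ is dual to $\cN$.

\begin{proposition}\label{prop:fam}
\begin{enumerate}
\item There is a perfect pairing $[\ ,\ ]:\cM\times\cM'\to\Lambda$. At $\chi\in\fX_{j+r}$ of conductor $p^n$, it is $c_n\langle t^nU_p^{-n}\Phi,\Phi'\rangle$, where $\langle\ ,\ \rangle$ is the bilinear Petersson pairing and $c_n\ne0$ depends only on $n$.
\item If $U$ fixes $\varphi$, the forms $\Theta_\varphi(\phi)_\chi$ are the specializations of an element $\Theta_\varphi(\phi)\in\cM\otimes_\Lambda\tilde\Lambda$. Each $T_{v,i}$ acts on it by a unit of $\Z_p$, and $U_p$ acts by $1$. The same holds for $\Theta'$.
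\end{enumerate}
\end{proposition}
\begin{proof}
(1) Translation by $t^n$, normalized like $U_p^n$, is an integral map from level $I_n$ to level $t^nI_nt^{-n}$. Its two composites with the trace in the other direction are $U_p^n$ and the adjoint of the operator $U_p^n$ on the primed forms. It therefore identifies $\cM_n$ with the $\Lambda_n$-dual of $\cM_n'$, under summation over double cosets. The trace of $t^{n+1}\Phi$ to level $t^nI_nt^{-n}$ is $t^nU_p\Phi$, so the pairings are compatible as $n$ varies.

(2) The group $I_n$ acts on $\varphi_\chi$ by $\nu_\chi(\det A)$. The double coset of $t_{v,i}$ has representatives $\left(\begin{smallmatrix}1&B\\0&D\end{smallmatrix}\right)t_{v,i}$. After normalization, such an element restricts $\varphi_\chi$ to the set where the last $i$ columns of $y_1B+y_2D$ vanish modulo $p$. For fixed $D$, these sets partition the support as $B$ varies. So the eigenvalue is the number of $i$-dimensional subspaces of $\F_p^{2j}$. This is a unit, and it is $1$ for $i=2j$.

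Finally, $H(\A_f)$ is a finite union of sets $H(F)hU\GL_m(\cO_p)$ with $h_p=1$. All values of all the lifts are thus given by \eqref{eq:lift}, with the integrand translated by $\GL_m(\cO_p)$. Only finitely many measures occur, so Proposition~\ref{prop:meas} gives the interpolation.
\end{proof}

\subsection{Non-vanishing}
\begin{proposition}\label{prop:nv}
Let $\chi_0$ be a character of $\Gamma$. Suppose that $j$ is large and that $(\chi,j)$ is $p$-adically close to $(\chi_0,0)$. For every non-zero $\phi\in\cN$ there is a $U_G$-invariant $\varphi\in\omega_S^\circ$ such that $\Theta_\varphi(\phi)$ does not vanish at $\chi$. The same holds for $\Theta'$.
\end{proposition}
\begin{proof}
Write $\sV=\sW\oplus\sW^2\oplus\sW^{j-2}$, and take $\varphi=\varphi_1\otimes\varphi_2\otimes\varphi_3$ accordingly. In \eqref{eq:lift}, take $h=1$ and choose $e\neq0$ so that the polynomials in $\tau\otimes e$ involve only $y_1$. The term indexed by $g$ becomes
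\begin{equation}\label{eq:term}
\tilde\chi(\det g)\,u_{\varphi_2}(g)\,u_{\varphi_3}(g)\int_{\GL_2(\cO_p)}(\phi(g)\otimes e)(y_1)\,\nu_\chi(\det y_1)\,d\mu_{g\varphi_1}(y_1),
\end{equation}
where $u_{\varphi_2}$ and $u_{\varphi_3}$ are the theta constants of \S\ref{app:const}.

Fix representatives $g_1,\dots,g_k\in G_S$ at level $U_G$. By Proposition~\ref{prop:meas}(2), there is a finite set of vectors $\varphi_1$ with the following property at $(\chi_0,0)$. For each $i$, the integrals in \eqref{eq:term} at $g=g_i$, viewed as linear forms in $\phi(g_i)\in\tau$, have no common zero other than $0$. By continuity, the same holds near $(\chi_0,0)$. For each $i$, Lemma~\ref{lem:const}(1) gives a vector $\varphi_2$, supported on isomorphisms, with $u_{\varphi_2}(g_i)\ne0$. Choose a small $U'\subset U_G$ that fixes all these vectors. None of these choices depends on $j$.

Now let $\phi\neq0$. Pick $i$ with $\phi(g_i)\ne0$, and then $\varphi_1$ for which the integral at $g_i$ is non-zero. If $j$ is large in terms of $U'$, Lemma~\ref{lem:const}(2) gives a $U'$-invariant $\varphi_3$ such that $u_{\varphi_3}$ has support $G(F)g_iU'U_G^S$. Exactly one term of \eqref{eq:lift} is then non-zero. The vector $\varphi$ lies in $\omega_S^\circ$, and averaging it over $U_G$ does not change the lift.
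\end{proof}

\section{Studying the congruence ideal}\label{sec:eta}
By \cite[Corollaire 5.3]{La}, every automorphic representation $\Pi$ of $H$ has a base change $\boxplus_i\tau_i[d_i]$ to $\GL_m(\A_E)$. Here $\tau_i$ is cuspidal and conjugate self-dual, and $\tau_i[d_i]$ is the Speh representation. The base change is compatible with $\Pi$ at archimedean, split and unramified places. So $\Pi$ has a semisimple representation $R_\Pi$ of $G_E$, de Rham at $p$, which matches the base change at every finite place \cite{Ca}.

We normalize $R_\Pi$ so that its conjugate is $R_\Pi^\vee(1)$. By the unramified theta correspondence, and after conjugating all $R_\Pi$ if necessary, the lift of $\pi_\chi$ has Galois representation
\begin{equation}\label{eq:galois}
V\psi\chi\oplus\delta_1\oplus\dots\oplus\delta_{2j},\qquad\delta_i=\varepsilon^{j+1-i}.
\end{equation}
The Hodge--Tate weights of $V\psi\chi$ are $j+2r$ and $j+1$ above $\fp$. They are $-j$ and $1-j-2r$ above $\bar\fp$.

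Let $\Pi$ contribute to the fibre $\cM_\chi$, where $\chi\in\fX_{j+r}$ and $\nu_\chi\ne1$. For $v\mid p$, the component $\Pi_v$ is the irreducible induction of $\sigma_1\boxtimes\sigma_2$ from $\GL_2\times\GL_{2j}$, where $\sigma_1\otimes\tilde\chi_v^{-1}$ and $\sigma_2$ are spherical. The ordinary vectors inject into the Jacquet module. Since the two factors have different inertial types, these vectors form a line. On this line, $T_{v,i}$ acts by a fixed constant times the $i$-th elementary symmetric function in the inverse Satake parameters of $\sigma_2$.

Consider the $\Lambda$-algebra of endomorphisms of $\cM$ generated by the $T_{v,i}$ and the Hecke operators at the places outside $S\cup\{p\}$ that split in $E$. By the above it is reduced. We always take $U$ so small that some $\Theta_\varphi(\phi)$ is non-zero. Its eigenvalues give a homomorphism $\lambda$ from this algebra to $\Lambda$. Let $\TT$ be the local factor through which $\lambda$ factors, and put
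\[J=\ker(\lambda:\TT\to\Lambda),\qquad\eta=\lambda(\Ann_\TT J)\neq0.\]
Write $\cL^S_E$ and $\cD^S_E$ for the products of the functions of \S\ref{sec:sel} attached to $f$ and $f'$.

\subsection{Comparison with the $p$-adic $L$-function}
Besides Howe duality \cite{Ho,GT}, we use three results on theta lifts.
\begin{itemize}
\item[(a)] \emph{The inner product formula} \cite{Li}. The pairing of the lifts of $\phi$ and $\phi'$ by $\Phi\in\omega$ and $\Phi'\in\omega^\vee$ is a non-zero constant times $\int_{G(\A)}\langle g\Phi,\Phi'\rangle\langle g\phi,\phi'\rangle\,dg$. At an unramified place, the local integral is the standard $L$-factor at $(m-1)/2$, divided by abelian factors that do not depend on $\phi$.
\item[(b)] \emph{The pole criterion} (\cite[\S\S9--10]{Ya}, \cite[Theorem 10.1]{BMM}). If the rightmost pole of the partial standard $L$-function of $\Pi$ is at $(m-1)/2$, then $\Pi$ is not orthogonal to the theta lifts from some hermitian plane.
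\item[(c)] \emph{The conservation relation} \cite{SZ}. As $m>4$, an irreducible representation of $H(F_v)$ occurs in the theta correspondence with at most one hermitian plane.
\end{itemize}

\begin{proposition}\label{prop:an}
Let $(\chi_1,j)$ be as in Proposition~\ref{prop:nv}. For a suitable level $U$ we have $\ord_{\chi_1}\cL^S_E(\cdot,j)\le\ord_{\chi_1}\eta$.
\end{proposition}
\begin{proof}
For $U_G$-invariant vectors $\varphi\in\omega_S^\circ$ and $\varphi'\in(\omega_S^\vee)^\circ$, and $U$ fixing both, put
\[A=\Theta_\varphi\circ{}^t\Theta'_{\varphi'}:\ \cM\otimes\tilde\Lambda\to\cN\otimes\tilde\Lambda\to\cM\otimes\tilde\Lambda .\]
By Proposition~\ref{prop:nv}, we can choose first $\varphi'$ and then $\varphi$ so that $A$ does not vanish at $\chi_1$. Lemma~\ref{lem:op} gives an element $\mathbf h$ of the Hecke algebra of $H_S$, of level $U$, with
\begin{equation}\label{eq:h}
\mathbf h\alpha=\int_{G_S}\langle\alpha,g\varphi'\rangle\,g\varphi\,dg\qquad(\alpha\in\omega_S).
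\end{equation}
It is a finite linear combination of double cosets, so it acts on $\cM\otimes\tilde\Lambda$. In the first two steps, $\chi\in\fX_{j+r}$ has large conductor $p^n$.

\emph{Step 1: the inner product.} Let $\alpha\in\omega_S$, and let $\phi$ be as in $\cN$ but of any level at $S$. By (a) and Proposition~\ref{prop:fam},
\begin{equation}\label{eq:rallis}
[\Theta_\alpha(\phi),\Theta'_{\varphi'}(\phi')]_\chi=\mathcal Z(\chi)\int_{G_S}\langle g\alpha,\varphi'\rangle\langle\pi_\chi(g)\phi,\phi'\rangle\,dg,
\end{equation}
where $\mathcal Z(\chi)$ is the contribution of the places outside $S$.

The archimedean integral is a non-zero constant, by Schur orthogonality. At $p$ we pair $t^n\varphi_\chi$ with the Fourier transform of the test vector for $\omega^\vee$, which has the same shape as $\varphi_\chi$. The Fourier transform of $\nu_\chi(\det y_1)1_{\GL_2(\cO_p)}$ is supported on $p^{-n}\GL_2(\cO_p)$. There it equals $\nu_\chi^{-1}(\det p^ny_1)$ times Gauss sums and a power of $p$. So the integrand at $p$ is supported on $g\in p^{-n}\GL_2(\cO_p)$ and is constant there, and the integral is $\approx1$. Since $(m-1)/2=\frac12+j$, we conclude from \eqref{eq:interp} that
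\begin{equation}\label{eq:Z}
\mathcal Z(\chi)\approx\cL^S_E(\chi,j).
\end{equation}
Moreover $\mathcal Z(\chi)\ne0$, because the Euler product converges absolutely.

\emph{Step 2: $A=\mathcal Z(\chi)\mathbf h$ on the $\lambda$-eigenspace of $\cM_\chi$.} Any $\Pi$ contributing to this eigenspace has the same base change as the lift of $\pi_\chi$. Hence it has the same components outside $S$. We decompose the automorphic forms on $H$ into the span of the theta lifts from $G$ and its orthogonal complement.

Suppose that $\Pi$ lies in the complement. Then $A$ kills it. By \eqref{eq:galois} and (b), $\Pi$ is not orthogonal to the lifts from some plane $\sW'$, and $\sW'\not\simeq\sW$. By (c), the two planes agree outside $S$. So they differ at a place above $S$, and $\mathbf h$ kills $\Pi$ by Lemma~\ref{lem:op}.

Suppose instead that $\Pi$ is a lift from $G$. By Howe duality, it is the lift of a representation that agrees with $\pi_\chi$ outside $S$. The vectors of $\Pi^S$ that contribute to $\cM_\chi$ form a line. Our test vectors span this line, since $\mathcal Z(\chi)\ne0$. So the contribution of $\Pi$ is spanned by forms $\Theta_\alpha(\phi)_\chi$ as in Step 1. Put $\phi_1=\int_{G_S}\langle g\alpha,\varphi'\rangle\pi_\chi(g)\phi\,dg\in\cN$. By \eqref{eq:h}, $\mathbf h$ takes $\Theta_\alpha(\phi)_\chi$ to $\Theta_\varphi(\phi_1)_\chi$. By \eqref{eq:rallis}, $A$ takes it to $\mathcal Z(\chi)\Theta_\varphi(\phi_1)_\chi$.

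\emph{Step 3.} Let $a\in\Ann_\TT J$ with $\lambda(a)\ne0$. Then $a$ maps $\cM_\chi$ into the $\lambda$-eigenspace, and $A$ kills the other eigenspaces. Thus $\lambda(a)A=Aa=\mathcal Z(\chi)\,\mathbf ha$ at every $\chi$ as above. Choose a matrix entry $A_{ik}$ that does not vanish at $\chi_1$. By \eqref{eq:Z} and Lemma~\ref{lem:rigid}, the functions $\lambda(a)A_{ik}$ and $\cL^S_E(\cdot,j)\,(\mathbf ha)_{ik}$ have the same divisor. The proposition follows.
\end{proof}

\subsection{Comparison with the Selmer group}
By Chebotarev's theorem, the traces of the $R_\Pi$ glue to a continuous pseudocharacter of $G_{E,S\cup\{p\}}$ with values in $\TT$. For a minimal prime $\fa$ of $\TT$, let $R_\fa$ be the associated semisimple representation over an algebraic closure of the fraction field of $\TT/\fa$.

\begin{lemma}\label{lem:fil}
Let $w\mid p$ be a place of $E$. There are unramified twists $\delta_{w,i}:G_{E_w}\to\TT^\times$ of the $\delta_i$, with $\lambda\circ\delta_{w,i}=\delta_i$, for which the following holds. Each $R_\fa|_{G_{E_w}}$ has an increasing filtration whose graded pieces are $\delta_{w,1},\dots,\delta_{w,2j}$, in this order, and one piece of dimension two. That piece comes first if $w\mid\fp$ and last if $w\mid\bar\fp$.
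\end{lemma}
\begin{proof}
The $T_{v,i}$ are units of $\TT$. So the polynomial over $\TT$ that gives the Satake parameters of $\sigma_2$ has the same Newton polygon everywhere as it has for \eqref{eq:galois}. The slopes are distinct, and Hensel's lemma factors the polynomial. Its roots define the $\delta_{w,i}$.

For a classical point $\Pi$ with $\nu_\chi\ne1$, the Weil--Deligne representation at $w$ is a direct sum of two pieces with different inertial types. One has rank two. The other has the Frobenius eigenvalues of the $\delta_{w,i}$. The Hodge--Tate weights are those of \eqref{eq:galois}. Each step of the asserted filtration is thus a sub-object whose Newton number is the smallest possible Hodge number in its rank. By weak admissibility, it comes from a subrepresentation. These points are Zariski dense on every component and the flag variety is proper, so the filtration exists on $R_\fa$.
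\end{proof}

\begin{proposition}\label{prop:alg}
For every character $\chi$ of $\Gamma$ we have $\ord_\chi\eta\le\ord_\chi\cD^S_E(\cdot,j)$.
\end{proposition}
\begin{proof}
We may assume that $\chi$ is a zero of $\eta$, with values in $\cO$. Let $\Lambda_\chi$ be the completed local ring of $\Lambda$ at $\chi$. Let $B$ be the completed local ring of $\TT/\Ann J$ at $\chi\circ\lambda$. Then $B$ is reduced, its minimal primes lie over primes $\fa\ne J$, and $B/JB=\Lambda_\chi/\eta$.

Put $\delta_0=V\psi\chi|_{G_E}$. The residual constituents $\delta_0,\dots,\delta_{2j}$ are absolutely irreducible and distinct. Let $\cA$ be the quotient of $B[G_E]$ by the kernel of the pseudocharacter. By \cite[Theorem 1.4.4 and Proposition 1.5.1]{BC}, $\cA$ is finite and torsion-free over $B$. It has orthogonal idempotents $e_0,\dots,e_{2j}$, attached to the $\delta_i$, such that the modules $\cA_{ki}=e_k\cA e_i$ satisfy
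\begin{equation}\label{eq:gma}
\cA_{00}=M_2(B),\qquad\cA_{ii}=B\ \ (i\ge1),\qquad\cA_{ik}\cA_{ki}\subset J\cA_{ii}\ \ (k\ne i).
\end{equation}
Modulo $J$, the diagonal blocks give $V\psi\Psi$ and the $\delta_i$.

The module $\cA e_1$ embeds in a sum of copies of the $R_\fa$, after extension of scalars. So each of its quotients inherits the filtrations of Lemma~\ref{lem:fil}. The composition factors of the piece labelled $\delta_{w,i}$ are all equal to $\delta_i$. Those of the remaining piece are constituents of $\delta_0|_{G_{E_w}}$, and by Lemma~\ref{lem:disj} none of them is a power of $\varepsilon$.

\emph{Step 1: $\cA_{k1}=\cA_{k0}\cA_{01}$ for $k\ge2$.} Consider $\cA e_1/\cA e_0\cA e_1$ modulo the maximal ideal of $B$. Its unique simple quotient is $\delta_1$, which occurs once, and $\delta_0$ does not occur. If the claim fails, this module has a quotient that is a non-split extension of $\delta_1$ by some $\delta_k$ with $k\ge2$.

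This extension splits above $p$, because $\delta_1$ precedes $\delta_k$ in the filtration. It splits at the other places, because $H^1(E_w,\Q_p(1-k))=0$ for $w\nmid p$. The group of locally trivial classes is dual to a subgroup of $H^2(G_{E,S\cup\{p\}},\Q_p(k))$. The latter vanishes by Soul\'e's theorem \cite{So}, which is a contradiction.

\emph{Step 2: $\cA_{01}$ is a faithful $B$-module.} Suppose that it vanishes at a minimal prime of $B$, lying over $\fa$. By Step 1, $\cA e_1$ has rank one there. So $R_\fa$ contains a character $\delta$ that reduces to $\delta_1$. Above $p$ this character must be $\delta_{w,1}$, so $\delta\delta_1^{-1}$ is unramified outside $S$. It has finite order by class field theory. It is trivial modulo a prime of residue characteristic zero, so $\delta=\delta_1$.

Let $\Pi$ be a classical point of $\TT/\fa$ above $\chi'$, with $\nu_{\chi'}\ne1$. Then $R_\Pi$ contains $\delta_1$. At a good place of norm $q$, this gives a Satake parameter of absolute value $q^{\pm(2j-1)/2}$. By the Jacquet--Shalika bound, some $d_i$ is at least $2j$. As $4j>m$, this $\tau_i$ is a character. The inertial type at $p$ forces $d_i=2j$. The remaining constituents are too small to contain $\delta_1$, so $\tau_i=1$. Therefore
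\[R_\Pi=\rho\chi'\oplus\delta_1\oplus\dots\oplus\delta_{2j},\]
where $\rho$ comes from an isobaric representation of $\GL_2(\A_E)$.

This representation has a fixed infinitesimal character and is unramified outside $S$. Its conductor is bounded, since the Swan conductors above $S$ depend only on the reduction of $R_\Pi$ modulo $p$. There are finitely many such representations, so one $\rho$ occurs for infinitely many $\chi'$. The pseudocharacter on $\TT/\fa$ is then $\tr(\rho)\Psi+\sum\delta_i$. Specializing at $\chi\circ\lambda$ gives $\rho=V\psi$. The Galois representation determines all the Hecke eigenvalues, so $\fa=J$. This is a contradiction.

\emph{Step 3: the Selmer classes.} Write $\cA_{01}=\mathcal B^{\oplus2}$. By Step 2, $\mathcal B$ has zero Fitting ideal, so $\mathcal B/J\mathcal B$ has length at least $\ord_\chi\eta$. By Step 1 and \eqref{eq:gma}, the image of $\bigoplus_{k\ge2}\cA_{k1}$ in $\cA e_1/J\cA e_1$ is a submodule. The quotient is an extension of continuous representations
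\[0\to V\psi\Psi\otimes\mathcal B/J\mathcal B\to\mathcal E\to\delta_1\otimes\Lambda_\chi/\eta\to0 .\]
Above $\bar\fp$ it is split by the first step of the filtration.

Its push-out along a non-zero map $\mathcal B/J\mathcal B\to\Lambda_\chi/\eta$ does not split. Indeed, a splitting would give a non-zero map from $\cA e_1$ to a module killed by $e_1$. We obtain a submodule of
\[H^1\big(G_{E,S\cup\{p\}},V\psi\Psi\varepsilon^{-j}\otimes\Lambda_\chi/\eta\big)\]
of length at least $\ord_\chi\eta$, whose classes are trivial above $\bar\fp$. By Shapiro's lemma and Lemma~\ref{lem:cx}(1), such a submodule has length at most $\ord_\chi\cD^S_E(\cdot,j)$.
\end{proof}

\subsection{Returning to the centre}
From now on, a prime on $T$, $\fL$ or $\cD$ denotes the object attached to $f'$.

\begin{theorem}\label{thm:lower}
The element $(\fL_\psi\fL'_\psi)^2$ divides $\cD_d(\psi\Psi)\cD'_d(\psi\Psi)$ in $\Lambda^\ur[1/p]$.
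\end{theorem}
\begin{proof}
By Lemma~\ref{lem:cx}(2), it suffices to show that $\ord_{\chi_0}\cL^S_E(\cdot,0)\le\ord_{\chi_0}\cD^S_E(\cdot,0)$ for each $\chi_0$. We may assume that $\cD^S_E(\cdot,0)\ne0$. Both functions are quotients of bounded series in two variables, none of which vanishes identically on $s=0$. Choose a small closed disc about $\chi_0$ in which these series have no zero other than $\chi_0$ when $s=0$. For $s$ close to $0$, each series has the same number of zeros in the disc as for $s=0$.

Take $j=(p-1)p^k$ with $k$ large. By Propositions~\ref{prop:an} and~\ref{prop:alg}, we have $\ord_\chi\cL^S_E(\cdot,j)\le\ord_\chi\cD^S_E(\cdot,j)$ for every $\chi$ in the disc. Summing over the disc gives the result.
\end{proof}

\section{The proof of Theorem~\ref{thmA}}\label{sec:proof}
We keep the admissible field $F$. For $n\ge1$, let $L_n$ be generated over $K$ by the $n$-th layer of $K_\infty$, by $\mu_{p^n}$, and by the $p^n$-th roots of those $\alpha\in K^\times$ that generate the $p^n$-th power of an ideal. It is a finite solvable extension of $K$, unramified outside $p$. Put $u=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.

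A prime $\ell\nmid Npd_F$ is \emph{$n$-auxiliary for $f$} if it splits completely in $L_n$, is inert in $F$, and has Frobenius conjugate to $u$ on $T/\varpi^n$. Its Frobenius on $T'/\varpi^n$ is then conjugate to $-u$. Auxiliary primes for $f'$ are defined in the same way. Using inertia at a prime that divides $d_F$ but not $N$, we see that
\begin{equation}\label{eq:image}
\text{the image of $G_{L_n}$ in $\mathrm{Aut}(T)\times\Gal(F/\Q)$ contains $\SL_2(\Z_p)\times\Gal(F/\Q)$.}
\end{equation}

By class field theory, an $n$-auxiliary prime $\ell$ is the conductor of a cyclic ring class extension of degree $p^n$ that is totally ramified at $\ell$. Let $\Delta_\ell$ be its Galois group. For a square-free product $c$ of such primes, put $\Delta_c=\prod_{\ell\mid c}\Delta_\ell$. We view $\fL_c$ in $\Lambda^\ur[\Delta_c]$. We write $\cD_c\in\Lambda[\Delta_c]$ for the determinant attached to the tautological character.

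We adjust the Euler factors in \eqref{eq:norm}, as in \cite[\S IX.6]{Ru}. For $\ell=w\bar w$, put $E_\ell^\pm=\ell^{-r}a_\ell-\Fr_w^{\pm1}-\ell^{-1}\Fr_w^{\mp1}$. Then $E^\pm_\ell\equiv E_\ell\bmod p^n$, and $E_\ell^+E_\ell^-=P_wP_{\bar w}$ by \eqref{eq:euler}. Let $\mathbf N_\ell$ be the sum of the elements of $\Delta_\ell$, and define
\[\fL_c^\pm=\sum_{d\mid c}\fL_d\prod_{\ell\mid c/d}p^{-n}(E^\pm_\ell-E_\ell)\mathbf N_\ell,\qquad\cL_c=\fL_c^+\,\fL_c^-\,\fL_c^{\prime+}\,\fL_c^{\prime-}.\]
If $s_\ell$ is the endomorphism of the group ring that sends $\Delta_\ell$ to $1$, then \eqref{eq:norm} gives
\begin{equation}\label{eq:norm2}
s_\ell\fL_c^\pm=E_\ell^\pm\fL^\pm_{c/\ell}.
\end{equation}

\begin{lemma}\label{lem:div}
We have $\cD_c\cD'_c=Q_c\cL_c$ for some $Q_c\in\Lambda^\ur[\Delta_c]$. The image of $Q_c$ in $\Lambda^\ur$ is $Q_1$ times a unit.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:L}(1) and \eqref{eq:norm2}, $\cL_c$ has non-zero image in $\overline\F[[X]]$. We may therefore perform Weierstrass division of $\cD_c\cD'_c$ by $\cL_c$ over the local ring $\hat\cO^\ur[\Delta_c]$. Let $\psi$ be a character of $\Delta_c$, of conductor $d$. It takes $\cL_c$ and $\cD_c\cD_c'$ to the two elements in Theorem~\ref{thm:lower}, each multiplied by the Euler factors above $c/d$. So $\psi$ kills the remainder. As $\psi$ is arbitrary, the remainder is zero. The case $\psi=1$ gives the last assertion.
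\end{proof}

Let $\cR$ be $\cO$ or $\F[[X]]$, with uniformizer $\pi_\cR$, and let $\Lambda\to\cR$ be a surjection of $\cO$-algebras. Put $\cR_M=\cR/\pi_\cR^M$ and $T_M=T\Psi\otimes\cR_M$, so that $T_1=T/\varpi$. Over the fraction field of $\cR$, consider the local conditions that are full at $\fp$, zero at $\bar\fp$, and unramified elsewhere. Propagate them to $T_M$ as in \cite{MR}.

Let $n$ be large in terms of $M$, and let $w$ lie over an $n$-auxiliary prime for $f$. Then $H^1(K_w,T_M)$ is the sum of two self-orthogonal free modules of rank one. These are the unramified classes, and the \emph{transverse} classes, which vanish on a lift of Frobenius. The choice of lift does not matter, because $\ker(u-1)=\mathrm{im}(u-1)$. Let $\Sel_c(T_M)$ be the Selmer group with the transverse condition above $c$.

\begin{lemma}\label{lem:kill}
There is a $k_0$, independent of $M$ and $n$, such that $\Sel_c(T_M)=0$ for some product $c$ of at most $k_0$ primes that are $n$-auxiliary for $f$. The same holds for $f'$.
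\end{lemma}
\begin{proof}
The local conditions are cartesian, so $\Sel_c(T_M)[\pi_\cR]=\Sel_c(T_1)$ by \cite[\S\S3.5, 3.7]{MR}. Write $\mathcal S_c=\Sel_c(T_1)$, and denote complex conjugation by $x\mapsto\bar x$. The local conditions at $w$ and $\bar w$ are orthogonal complements, so the dual Selmer group is $\bar{\mathcal S}_c$.

\emph{The dimension of $\mathcal S_c$ is even.} The form $\sum_w\langle x_w,\bar y_w\rangle$ on $\bigoplus_{w\mid Npc}H^1(K_w,T_1)$ is symmetric. The global classes span a Lagrangian subspace, and so do the local conditions. The Bloch--Kato conditions propagated from $V$ give a third Lagrangian.

Replacing one Lagrangian of local conditions by another changes the dimension of the Selmer group, modulo $2$, by the codimension of their intersection. A pair $\{w,\bar w\}$ contributes, modulo $2$, the difference of the dimensions of the two conditions at $w$. Put $h_w=\dim H^0(K_w,T_1)$. For $w\nmid p$, both conditions have dimension $h_w$. At $\fp$, the dimensions are $h_\fp+2$ and $h_\fp+1$. So the two Selmer groups have opposite parities.

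By Flach's pairing \cite{Fl}, the residual Bloch--Kato group has the parity of $\dim H^1_f(K,V)$. By \cite[Theorem B]{Ne}, the parity conjecture holds at odd $p$ for residually irreducible newforms on $\Gamma_0(N)$. Apply it to $f$ and to its twist by $K$. Since $L(V|_{G_K},s)$ has sign $-1$, we find that $\dim H^1_f(K,V)$ is odd. This proves the claim.

\emph{Choosing a prime.} Let $L=L_nF(T/\varpi^n)$. A central element of $\Gal(L/K)$ acts on $T_1$ as $-1$, so restriction to $G_L$ is injective on $\mathcal V=\mathcal S_c+\bar{\mathcal S}_c$. By \eqref{eq:image}, some $g_0\in G_{L_n}$ acts as $u$ on $T$ and non-trivially on $F$. For $g\in G_L$, evaluation at $g_0g$ is a linear form
\[\beta:\mathcal V\to T_1/(u-1)T_1=\F.\]
These forms make up a coset of an additive subgroup, and this subgroup spans $\mathcal V^*$ because $T_1$ is irreducible. As $p>2$, no non-zero polynomial of degree at most $2$ vanishes on the coset. By Chebotarev's theorem, each such $\beta$ is localization at a place $w$ above a new $n$-auxiliary prime $\ell$. Localization at $\bar w$ is then $x\mapsto\beta(\bar x)$.

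\emph{Lowering the dimension.} Suppose that $\mathcal S_c\ne0$ is not contained in an eigenspace of conjugation. Choose independent $x,y\in\mathcal S_c$ that are not in a common eigenspace. Then $x\bar y-y\bar x\ne0$ in $\mathrm{Sym}^2\mathcal V$, by unique factorization. So we can choose $\ell$ such that $\mathcal S_c$ and $\bar{\mathcal S}_c$ both map onto the unramified classes at $w$ and $\bar w$. By global duality, $\dim\mathcal S_{c\ell}=\dim\mathcal S_c-2$.

Suppose instead that $\mathcal S_c\ne0$ lies in the eigenspace of sign $e$. Choose $\beta$ non-zero on $\mathcal S_c$. By duality, relaxing the conditions above $\ell$ adds one dimension, and the singular part of the new class has sign $-e$. Since $\dim\mathcal S_{c\ell}$ is even, $\mathcal S_{c\ell}$ is spanned by $\mathcal S_c\cap\ker\beta\ne0$ and one such class. It has the same dimension as $\mathcal S_c$ and lies in no eigenspace, so the first case applies to it. We may thus take $k_0=\dim\mathcal S_1$.
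\end{proof}

\begin{proposition}\label{prop:unit}
The element $Q_1$ is a unit.
\end{proposition}
\begin{proof}
Suppose not. Either $Q_1=0$, or $Q_1$ has a prime factor that divides the non-zero element $\cD_1\cD_1'$ of $\Lambda$. After enlarging $\cO$, we can therefore choose $\Lambda\to\cR$ as above so that $Q_1$ maps to $0$ in $\cR\hat\otimes\hat\cO^\ur$.

Take $M$ large, and then $n$ large. Let $c_1$ and $c_2$ be given by Lemma~\ref{lem:kill} for $f$ and $f'$, with $k_1$ and $k_2$ prime factors. Put $c=c_1c_2$ and $k=k_1+k_2$. As $k$ is bounded and $n$ is large, we can specialize $\Lambda[\Delta_c]$ to $R=\cR_M[t]/(t^{2k+1})$, sending a generator of each $\Delta_\ell$ to $1+t$. We suppress the extension of scalars to $\hat\cO^\ur$.

\emph{The analytic side.} Let $I$ be the augmentation ideal of $\cR_M[\Delta_c]$. For $\ell\mid c_1$ we have $E_\ell^\pm\in I$. The element $\prod_{\ell\mid c_1}(1-s_\ell)\fL^\pm_c$ lies in $I^{k_1}$. Expanding it and using \eqref{eq:norm2}, we find by induction that $\fL^\pm_c\in I^{k_1}$. In the same way $\fL^{\prime\pm}_c\in I^{k_2}$. Hence $t^{2k}$ divides $\cL_c$ in $R$. Also $t$ divides $Q_c$, by assumption. Lemma~\ref{lem:div} now gives
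\begin{equation}\label{eq:zero}
\cD_c\cD_c'=0\quad\text{in }R.
\end{equation}

\emph{The algebraic side.} For $w\mid c_2$, Frobenius acts on $T_1$ as $-u$, so the local cohomology of $T\otimes R$ vanishes. For $w\mid c_1$, a generator of tame inertia acts as $1+t$, and a suitable lift of Frobenius acts as $u$. Since $\ell\equiv1\bmod p^n$, the local cohomology is computed by the Koszul complex of $t$ and $u-1$. Up to an acyclic summand, this is the sum of two copies of $[R\xrightarrow tR]$, one in degrees $0,1$ and one in degrees $1,2$.

Impose the first copy as a local condition at each $w\mid c_1$, and call the resulting Selmer complex $\tilde C$. As in Lemma~\ref{lem:cx}(1), it is given by a square matrix. Its determinant $\tilde\cD$ satisfies $\cD_c=t^{2k_1}\tilde\cD$ up to a unit. At $t=0$, the new local condition is the transverse one.

Consider the map $H^1(\tilde C\otimes_R\cR_M)\to H^1(K,T_M)$. Its kernel comes from $H^0$, modulo $\pi_\cR^M$, of the cones of the local conditions at $\bar\fp$ and at $w\mid N$. These cones are fixed perfect complexes over $\cR$, with no $H^0$ over the fraction field (for $\bar\fp$ and $\cR=\cO$, see Lemma~\ref{lem:disj}). So the kernel has bounded length. The image meets $\Sel_{c_1}(T_M)=0$ in a submodule whose colength is at most the length of the torsion in $\bigoplus_{w\mid N}H^2(U_w)$, and the latter group is zero.

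The length of $H^1(\tilde C\otimes_R\cR_M)$ is therefore bounded independently of $M$, $n$ and $c$. For large $M$, this length is the valuation of $\tilde\cD|_{t=0}$. The same holds for $f'$. So $\tilde\cD\tilde\cD'|_{t=0}\ne0$ in $\cR_M$ for large $M$. Hence $t^{2k}\tilde\cD\tilde\cD'\ne0$ in $R$, which contradicts \eqref{eq:zero}.
\end{proof}

We can now prove Theorem~\ref{thmA}. By Proposition~\ref{prop:unit} and Lemma~\ref{lem:cx}(3), the modules $\cX(f)$ and $\cX(f')$ are torsion. Let $\mathfrak d(f)$ be the divisor of $\cD_1(\Psi)/\fL(f/K)^2$ on $\operatorname{Spec}\Lambda^\ur$. The proposition says that $\mathfrak d(f)+\mathfrak d(f')=0$.

Choose distinct primes $q_1,q_2\equiv1\bmod4p$ that split in $K$ and do not divide $N$. Let $f_i$ be the twist of $f$ by $\Q(\sqrt{q_i})$. The fields $\Q(\sqrt{q_i})$ are admissible for $f$, and $\Q(\sqrt{q_1q_2})$ is admissible for $f_1$. Therefore
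\[\mathfrak d(f)+\mathfrak d(f_1)=\mathfrak d(f)+\mathfrak d(f_2)=\mathfrak d(f_1)+\mathfrak d(f_2)=0 .\]
It follows that $\mathfrak d(f)=0$, which is Theorem~\ref{thmA}.\qed

\appendix
\section{Theta functions and the Weil representation}\label{app}
\subsection{Integrality of theta functions}
Let $\VV$ be a positive definite hermitian space over $K$, with symplectic form $\pm\tr_{K/\Q}(\sqrt{d_K}(x,y))$. In \S\ref{sec:theta} we take $\VV=\sW\otimes_E\sV$. Let $\omega$ be the adelic Heisenberg representation and $\theta$ its theta functional. We recall the dictionary of \cite[\S\S1--5]{Mu}.

For $\varphi\in\omega_f$, translate the vacuum vector by $z\in\VV_{\mathbb R}$, tensor with $\varphi$, and apply $\theta$. For the right choice of sign, the result is a Gaussian times a holomorphic function $\vartheta_\varphi(z)$. Given a lattice on which the symplectic form is even, $\varphi\mapsto\vartheta_\varphi$ identifies the vectors fixed by it with the canonical theta functions of trivial semicharacter. These are the sections of an ample line bundle on the quotient torus. For $u\in\VV$, the function $\vartheta_{u\varphi}(z)$ is $\vartheta_\varphi(z-u)$ times the exponential of an affine function that does not depend on $\varphi$.

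The Fock space is $\mathrm{Sym}(\VV\otimes_K\C)$, and $\theta(P\otimes\varphi)=(\partial_P\vartheta_\varphi)(0)$. Let $Y$ be the dual of $\VV_\fp$. Since $\C=\C_p$, the Fock space is the ring of polynomials on $Y$. We realize $\omega_p$ on Schwartz functions on $Y$, with $\VV_\fp$ acting by multiplication by characters.

Let $S\ni2$ be a finite set of primes with $p\notin S$. Let $\LL$ be a self-dual $\cO_K[1/S]$-lattice with an orthogonal basis, and let $Y_0$ be the dual of $\LL_\fp$. Outside $S\cup\{p\}$ we use the vectors fixed by $\LL$ and omit them from the notation. Part (1) below is a version of results of Bannai--Kobayashi \cite[\S2]{BK}.

\begin{proposition}\label{prop:meas}
There are $\Omega\ne0$ and a finite extension $\cO'$ of $\hat\cO^\ur$ with the following properties.
\begin{enumerate}
\item For $\varphi\in\omega_S$ there is a finite $\C_p$-linear combination $\mu_\varphi$ of $\cO'$-valued measures on $Y_0$ such that
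\[\theta(P\otimes\varphi_p\otimes\varphi)=\Omega^{\deg P}\int_{Y_0}P\varphi_p\,d\mu_\varphi\]
for all homogeneous $P$ and all locally constant $\varphi_p$ supported on $Y_0$.
\item No non-zero continuous function $Y_0\to\C_p$ is killed by all the $\mu_\varphi$.
\end{enumerate}
\end{proposition}
\begin{proof}
By taking tensor products, we may assume that $\VV=K$ and $\LL=\cO_K[1/S]$. Let $M$ be a sufficiently divisible product of primes in $S$, and put $A=\C/M\cO_K$. Choose a Weierstrass model with good reduction over $\cO'$, with formal parameter $t$. Write $\hat\vartheta(t)$ for the Taylor series of $\vartheta$. The formal group has height one, and its torsion is $A[\fp^\infty]$.

Let $\sigma$ be the canonical theta function with divisor $(0)$, scaled so that $\hat\sigma=t+\cdots$. The theta functions of the vectors fixed by $M\cO_K$ are the products $\sigma^D\rho$ with $\rho\in H^0(A,\cO(D\cdot0))$. Here $D$ is even and tends to infinity with $M$.

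Let $\alpha$ generate a positive power of $\bar\fp$, of norm $q$. The function $\sigma(\alpha z)^2/\sigma(z)^{2q}$ is rational, and $A[\alpha]$ is \'etale. Hence $g=\hat\sigma^2/t^2$ satisfies $g([\alpha]t)=g(t)^qh(t)$ with $h\in1+t\cO'[[t]]$. Each $\alpha^k-q$ is a unit, so induction on the coefficients shows that $g$ is integral. So is $\hat\sigma$. Thus every $\hat\vartheta_\varphi$ lies in $\C_p\otimes\cO'[[t]]$. By Riemann--Roch, the integral ones map onto $\cO'[[t]]/(t^{D-1})$.

For $u\in K_\fp/\cO_{K,\fp}=A[\fp^\infty]$, let $t_u$ be the corresponding point of the formal group. We claim that
\begin{equation}\label{eq:transl}
\hat\vartheta_{u\varphi}(t)=\hat\vartheta_\varphi(t\ominus t_u).
\end{equation}
Ratios of theta functions are rational, so it is enough to treat $\vartheta_\varphi=\sigma^D$. The function $\vartheta_{u\varphi}/\vartheta_\varphi$ is rational on $\C/\bar\fp^nM\cO_K$ for large $n$, and this curve has the same formal group as $A$. So the ratio $e_u(t)$ of the two sides of \eqref{eq:transl} is a quotient of bounded series. It satisfies $e_{u+u'}(t)=e_u(t)e_{u'}(t\ominus t_u)$.

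Now $\partial_z^2\log\vartheta_\varphi$ is rational, and $\partial_z^2\log\vartheta_{u\varphi}$ is its translate. Hence $\partial_z\log e_u$ is constant. It is additive in the torsion element $u$, so it is zero. Thus $u\mapsto e_u$ is a character of a $p$-group. This character is even, because $\sigma^D$ is, so it is trivial. This proves \eqref{eq:transl}.

Identify the formal group with $\hat{\mathbb G}_m$ so that $\ominus t_u$ corresponds to the character by which $u$ acts. Let $\mu_\varphi$ be the measure with Amice transform $\hat\vartheta_\varphi$. The derivation $\partial_z$ is a constant $\Omega$ times the standard invariant derivation, so \eqref{eq:transl} gives (1). As $M$ varies, the integral $\hat\vartheta_\varphi$ are $t$-adically dense in $\cO'[[t]]$. So all Mahler coefficients of a function killed by the $\mu_\varphi$ vanish, which gives (2).
\end{proof}

\subsection{A local Hecke operator}\label{app:loc}
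Let $v$ be a finite place of $F$. Write $\sV_v=X\oplus\sV_0\oplus X^*$, where $X$ and $X^*$ are totally isotropic of rank two. The mixed model of $\omega_v$ consists of the Schwartz functions on $\Hom(X,\sW_v)$ with values in the Weil representation $\omega_0$ of $\sW_v\otimes\sV_0$. Let $\omega_v^\circ$ be the subspace of functions supported on isomorphisms, and define $(\omega_v^\vee)^\circ$ in the same way. The next lemma uses the Mackey-theoretic description of the stable range, due to Howe and J.-S.~Li.

\begin{lemma}\label{lem:op}
Let $\varphi\in\omega_v^\circ$ and $\varphi'\in(\omega_v^\vee)^\circ$. There is a compactly supported measure on $H(F_v)$ that acts on $\omega_v$ by
\[\alpha\longmapsto\int_{G(F_v)}\langle\alpha,g\varphi'\rangle\,g\varphi\,dg,\]
and acts by zero on the Weil representation attached to any hermitian plane not isomorphic to $\sW_v$.
\end{lemma}
\begin{proof}
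Let $\mathsf N$ be the unipotent radical of the stabilizer of $X$, and let $\mathsf Z\subset\mathsf N$ be the central subgroup of hermitian matrices. The group $\GL(X)$ acts on $\omega_v$ by translation, up to a character. The group $\mathsf N$ acts on the value at $x$ by a representation $\rho_x$. The character of $\mathsf Z$ in $\rho_x$ is given by the Gram matrix $x^*x$.

On isomorphisms, $x\mapsto x^*x$ is a $G(F_v)$-torsor over an open set $\mathcal U$ of characters of $\mathsf Z$. For such $x$, the representation $\rho_x$ is a Heisenberg representation. So it is irreducible, and its matrix coefficients are compactly supported modulo $\mathsf Z$.

The operator in the statement has a locally constant, $G(F_v)$-equivariant kernel $k(x,x')\in\omega_0\otimes\omega_0^\vee$. It is supported on pairs of isomorphisms, and its support is compact modulo $G(F_v)$. Substitute $x'=xa$ with $a\in\GL(X)$. The operator becomes $\int B_a\,\omega_v(a)\,da$, where $a\mapsto B_a$ is locally constant and compactly supported. Each $B_a$ is multiplication by an equivariant function of $x$. We view it as a compactly supported family of finite rank operators $B_a(\beta)$ on $\rho_\beta$, for $\beta\in\mathcal U$. Put
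\[b_a(n)=\int_{\mathcal U}\deg(\rho_\beta)\tr\big(\rho_\beta(n)^{-1}B_a(\beta)\big)\,d\beta,\]
where $\deg$ is the formal degree. Then $b_a\in C_c^\infty(\mathsf N)$. By Fourier inversion on $\mathsf Z$ and Schur orthogonality, $b_a$ acts as $B_a$. It acts as zero wherever the character of $\mathsf Z$ lies outside $\mathcal U$. No Gram matrix coming from another plane lies in $\mathcal U$. So the measure $b_a(n)\,dn\,da$ has the required properties.
\end{proof}

\subsection{Theta constants}\label{app:const}
Take $\VV=\sW\otimes\sW^k$, with $S$ as in \S\ref{sec:theta}. For $\varphi\in\omega_S$ and $g\in G(\A_f)$, put $u_\varphi(g)=\vartheta_{g\varphi}(0)$, using the vectors fixed by $\LL$ at all primes outside $S$. We call $u_\varphi$ a theta constant of degree $k$. A product of $k$ theta constants of degree one is a theta constant of degree $k$. Since $u_\varphi$ transforms under $G(F)$ by a character, its support is a subset of the profinite set $Z=G(F)\backslash G(\A_f)/U_G^S$.

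\begin{lemma}\label{lem:const}
\begin{enumerate}
\item Let $k=2$. For each $g$ there is $\varphi\in\omega_S^\circ$ with $u_\varphi(g)\ne0$.
\item Let $U'\subset G_S$ be a sufficiently small compact open subgroup. For all large $k$, each $U'$-orbit in $Z$ is the support of some $u_\varphi$ of degree $k$ with $\varphi$ fixed by $U'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take $\varphi\ne0$ in $\omega_S^\circ$. Then $\vartheta_{g\varphi}$ is a non-zero section of a line bundle on an abelian variety $A$. For $\ell\in S$, the space $\omega_S^\circ$ is stable under the Lagrangian subspace of $\VV_\ell$ that acts by multiplication. The image of any Lagrangian in $A[\ell^\infty]$ is Zariski dense. Indeed, its closure is an abelian subvariety whose complement is isotropic for the polarization, and is therefore zero. So some translate of $\varphi$ works.

(2) First let $k=1$. We show that the linear forms $\varphi\mapsto u_\varphi(g)$, for $g\in Z$, are non-zero and pairwise non-proportional. Fix a small lattice $\LL_S\subset\VV_S$. Let $A_g$ be the quotient of $\VV_{\mathbb R}$ by the lattice with completions $g(\LL_S\times\hat\LL)$. The functions $\vartheta_{g\varphi}$, for $\varphi$ fixed by $\LL_S$, define an embedding $i_g$ of $A_g$ in a projective space that does not depend on $g$. For $y\in\VV_S/\LL_S$, the torsion point $-gy$ has coordinates $(u_{y\varphi}(g))_\varphi$. In particular the linear form is non-zero.

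Suppose that $g$ and $g'$ give proportional forms. Then $i_g(gy)=i_{g'}(g'y)$ for all $y$. These torsion points are Zariski dense, so $i_{g'}^{-1}i_g$ is an isomorphism $A_g\to A_{g'}$. It is given by some $\gamma\in\GL_\Q(\VV)$ that equals $g'g^{-1}$ on $\VV_S$ and takes $g\hat\LL$ to $g'\hat\LL$. The first property shows that $\gamma\in G(F)$. The second then shows that $g=g'$ in $Z$.

By compactness, finitely many theta constants of degree one have no common zero. Let $U'$ fix the corresponding vectors. Let $z\ne z'$ be two $U'$-orbits. By compactness again, finitely many theta constants of degree one map $z$ and $z'$ to disjoint finite subsets of a projective space. Choose a homogeneous polynomial that vanishes on the second set and nowhere on the first. The product of its finitely many $U'$-translates is invariant, vanishes on $z'$, and does not vanish on $z$.

Multiplying over all $z'\ne z$ gives an invariant theta constant with support $z$. To raise its degree, multiply it by powers of an invariant theta constant of degree one that does not vanish on $z$.
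\end{proof}

\end{document}
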